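# Verlinde positivity for Hernandez–Leclerc categories in all types and at all levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lee, Li and Park conjectured that every nonzero module in the Hernandez–Leclerc category $\mathcal C_{k-1}$ has positive image in the level $k$ Verlinde ring. We prove this for every untwisted type, level and height function. On a larger category we identify the coefficients of the image with dimensions of explicit vector spaces. We also prove the Kirillov–Kuniba–Nakanishi–Suzuki conjecture on quantum dimensions of Kirillov–Reshetikhin modules in all types.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra with Cartan matrix $(a_{ij})_{i,j\in I}$, weight lattice $P$, highest root $\theta$ and dual Coxeter number $h^\vee$. Normalize $(\alpha_i,\alpha_i)=2d_i$ with $\min d_i=1$, and put $d=\max d_i$ and $t_i=d/d_i$. Fix $k\ge1$.

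The Verlinde ring $R_k$ has a basis $[\mu]$ indexed by the set $P_k$ of dominant weights with $\langle\mu,\theta^\vee\rangle\le k$, and an involution $[\mu]^*=[-w_0\mu]$. We write $r\ge0$ if all coefficients of $r$ are nonnegative, and call $r$ *positive* if also $r\neq0$. The quantum dimension $\operatorname{qdim}:R_k\to\mathbb R$ is a $*$-invariant ring homomorphism that is positive on the basis. Since $[\mu][\mu]^*-1\ge0$, we have $\operatorname{qdim}[\mu]\ge1$. Equality holds exactly when $[\mu][\mu]^*=1$, and then $[\mu]$ is called a *simple current*.

Let $U$ be the untwisted quantum affine algebra of $\mathfrak g$, without derivation, over $\overline{\mathbb C(q)}$. All $U$-modules are finite-dimensional of type 1. Restriction to $U_q(\mathfrak g)$ followed by projection to $R_k$ defines a ring homomorphism $\phi$ on the Grothendieck ring. By Weyl's character formula,
$$\phi(V)=\sum_{\mu\in P_k}c_\mu(V)[\mu],\qquad c_\mu(V)=\sum_{w\in\widehat W}(-1)^{\ell(w)}\dim V_{w\cdot\mu},\tag{1}$$
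where the affine Weyl group $\widehat W$ acts by the level $k$ dot action. Put $\operatorname{qdim}V=\operatorname{qdim}\phi(V)$. Let $W^{(i)}_m$ be a Kirillov–Reshetikhin (KR) module of highest weight $m\omega_i$, and put $Q^{(i)}_m=\phi(W^{(i)}_m)$ and $D^{(i)}_m=\operatorname{qdim}W^{(i)}_m$.

### Previous results

Lee, Li and Park [LLP] conjectured that $\phi(V)$ is positive for all nonzero $V\in\mathcal C_{k-1}$, and is a unit only for frozen $V$. The best earlier results known to me are the following.

* Positivity holds in type $A_1$ at all levels, and in types $A_n,E_6,E_7,E_8$ at level 2 for particular height functions [LLP].
* The weaker inequality $\operatorname{qdim}V>0$ holds on $\mathcal C_{k-1}$ if the KNS conjecture of Kirillov and Kuniba–Nakanishi–Suzuki [KNS, Conjecture 14.2] holds [LLP].
* The KNS conjecture is known in classical types [Lee], in type $E_6$, and partly in types $E_7,E_8$ [Gl]. See [Na2] for level 1.

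More recently, Mizuno [Mi] realized the spectrum of the Verlinde ring through rotation-fixed points of a braid variety. That theorem describes the ring, rather than the signs in (1).

### New results

The category $\mathcal C_{k-1}$ and its frozen modules are recalled in §3.

**Theorem A.** *For every $\mathfrak g$, $k$ and height function, and every nonzero $V\in\mathcal C_{k-1}$:*

1. *$\phi(V)$ is positive. In particular $\operatorname{qdim}V\ge1$.*
2. *$\phi(V)$ is a simple current if and only if $\operatorname{qdim}V=1$, if and only if $V$ is frozen.*

The word "unit" in [LLP] has to be read as "simple current". Indeed, for $\mathfrak{sl}_2$ at level 3 we have $[\omega]([\omega]-[3\omega])=1$, although the fundamental module is not frozen.

In §3 we define a larger monoidal category $\mathcal C_T\supset\mathcal C_{k-1}$, whose range of spectral parameters is longer by $dh^\vee$.

**Theorem B.** *For $V\in\mathcal C_T$ and $\mu\in P_k$,*
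$$c_\mu(V)=\dim\{v\in V_\mu:\ e_iv=0\ (i\in I),\ \ e_0^{k+1}v=0\}.$$

**Theorem C.** *For every $\mathfrak g$, $k$ and $i\in I$, with $n=t_ik$:*

1. *$Q^{(i)}_m$ is positive for $0\le m\le n$, and $Q^{(i)}_n$ is a simple current.*
2. *$Q^{(i)}_{n-m}=Q^{(i)}_n\,(Q^{(i)}_m)^*$, and hence $D^{(i)}_{n-m}=D^{(i)}_m$, for $0\le m\le n$.*
3. *$D^{(i)}_{m-1}<D^{(i)}_m$ for $1\le m\le n/2$.*
4. *$Q^{(i)}_m=0$ for $n<m<t_i(k+h^\vee)$.*

Theorem C contains the KNS conjecture, and Lee's conjecture in the form quoted in [LLP]. We do not treat the periodicity for larger $m$ conjectured in [Lee].

### Method

The sum (1) is the Euler characteristic of a BGG complex. The key step is an isomorphism between the complexes of $V\otimes V'$ and $V'(q^N)\otimes V$, where
$$N=2d(k+h^\vee).$$
On $\mathcal C_T$ it lets us move the factors of a standard module apart until the module becomes simple. We then specialize to $q=1$ and apply a theorem of Kato and Loktev [KL].

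The cohomological approach to fusion rules is due to Teleman [Te]. The shift $q^N$ is the step of the quantum KZ equation [FR1]. The spaces in Theorem B are spaces of $q$-vertex operators as in [DJO].

## 2. Notation and quoted results

For $x=(i,s)\in I\times\mathbb Z$, call $s$ the *degree* of $x$, and put
$$x[n]=(i,s+n),\quad x^+=x[2d_i],\quad \bar x=(i,-s),\quad \mathcal Dx=(i^*,s+dh^\vee),$$
where $\alpha_{i^*}=-w_0\alpha_i$. These operations also act on sets and on monomials in the variables $Y_x=Y_{i,q^s}$. A *row* is an orbit of $x\mapsto x^+$.

Let $u_x(m)$ be the exponent of $Y_x$ in a monomial $m$. For dominant $m$, let $L(m)$ be the corresponding simple module, and put $V_x=L(Y_x)$. The KR modules are the modules $L(Y_xY_{x^+}\cdots Y_y)$ attached to segments of rows. Put
$$A_x=Y_xY_{x^+}\prod_{j\ne i}\ \prod_{r=1}^{-a_{ji}}Y^{-1}_{(j,\ s+d_i+a_{ji}+2r-1)}.$$
This is the usual $A_{i,q^{s+d_i}}$. Its *support* is the set of indices of its variables. The indices with negative exponent have degrees strictly between those of $x$ and $x^+$.

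We use the following published results.

**(F1)** [FR2, FM] The $q$-character $\chi_q$ is an injective ring homomorphism. All monomials of $\chi_q(L(m))$ have the form $m\prod A_y^{-1}$, and the $A_y$ are algebraically independent. The character $\chi_q(V_x)$ contains $Y_{\mathcal Dx}^{-1}$, and its only dominant monomial is $Y_x$. For each $j\in I$, $\chi_q(V_x)$ is an integer combination of elements
$$E_j(m)=m\prod_{y\in\{j\}\times\mathbb Z}(1+A_y^{-1})^{u_y(m)},$$
where $m$ is $j$-dominant, meaning that these exponents $u_y(m)$ are nonnegative.

**(F2)** [FM, H2] The two duals of $L(m)$ are $L(\mathcal D^{\pm1}m)$. The substitution $Y_x\mapsto Y_{\bar x}^{-1}$ sends $\chi_q(L(m))$ to $\chi_q(L(\overline{\mathcal Dm}))$.

**(F3)** [Ka, Ch2, H3] If the $x_r$ are ordered monotonically by degree, in the direction fixed by the conventions, then $V_{x_1}\otimes\dots\otimes V_{x_n}$ is generated by its highest weight vector. It therefore surjects onto $L(\prod Y_{x_r})$. A tensor product of simple modules is simple if its factors have pairwise simple tensor products.

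**(F4)** [Na1, H1] For $m=Y_xY_{x^+}\cdots Y_y$, every monomial of $\chi_q(L(m))$ other than $m$ has the form $mA_y^{-1}\prod A_{y'}^{-1}$. The characters of KR modules, and hence their images in $R_k$, satisfy the $Q$-system
$$(Q^{(i)}_m)^2=Q^{(i)}_{m-1}Q^{(i)}_{m+1}+\prod_{j:\,a_{ij}<0}\ \prod_{r=0}^{|a_{ij}|-1}Q^{(j)}_{\lfloor t_jm/t_i+r/|a_{ij}|\rfloor}.\tag{2}$$

Let $\mathfrak g[z]$ be the nonpositive part of the affine Lie algebra, so that $f_0=e_\theta\otimes z$. Let $W(\lambda)$ be its graded local Weyl module. This is the universal finite-dimensional module generated by a vector of weight $\lambda$ killed by $\mathfrak n^+[z]$ and $z\mathfrak h[z]$. For a $\mathfrak g[z]$-module $X$, let $X_{(a)}$ be its pull-back under $z\mapsto z+a$. Put $\mathbb A=\mathbb C[q]_{(q-1)}$.

**(F5)** [CP2, Ch1] The module $L(m)$ is defined over $\mathbb C(q)$. Its highest weight vector generates an $\mathbb A$-lattice whose reduction at $q=1$ is $X_{(a)}$, where $X$ is a quotient of $W(\operatorname{wt}m)$ and $a=\pm1$ depends on conventions. Moreover [FL, Nao],
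$$\dim W\Big(\sum_i\lambda_i\omega_i\Big)=\prod_i(\dim V_{(i,0)})^{\lambda_i}.$$

**(F6)** [KL, second theorem of the Introduction] Let $L_k(\mu)$ be the integrable highest weight module of level $k$ attached to $\mu\in P_k$. For every $\mathfrak g$ and every dominant $\lambda$,
$$H_j(\mathfrak g[z],\mathfrak g;\,W(\lambda)\otimes L_k(\mu))=0\qquad(j>0).$$

## 3. The categories

For $Z\subset I\times\mathbb Z$, let $\mathcal C_Z$ consist of the modules whose composition factors are $L(m)$ with $m$ a monomial in the $Y_x$, $x\in Z$.

Call $\Phi\subset I\times\mathbb Z$ a **cut** if, for all $x$:

* (C1) if $x\in\Phi$, then $\operatorname{supp}A_x\subset\Phi$;
* (C2) if $\operatorname{supp}A_x$ meets $\Phi$, then $x^+\in\Phi$.

For example, $\{(i,s):s>0\}$ is a cut. If $\Phi$ is a cut, so are $\Phi[n]$, $\mathcal D^{\pm1}\Phi$ and the complement of $\bar\Phi$. The last operation exchanges (C1) and (C2). Also $\Phi[2d]\subset\Phi$ by (C1).

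The next lemma adapts standard $q$-character arguments from [FM, HL].

**Lemma 1.** *Let $\Phi$ and $\Psi$ be cuts.*

* (a) *If $x\in\Phi$, then $\chi_q(V_x)$ involves only variables from $\Phi$. In particular $\mathcal D\Phi\subset\Phi$.*
* (b) *If $x\notin\Phi$ and $y\in\mathcal D\Phi$, then $V_x\otimes V_y$ is simple and isomorphic to $V_y\otimes V_x$.*
* (c) *Suppose $m$ involves no variable from $\Psi$ and $m'=m\prod_rA_{y_r}^{-1}$ is dominant. Then no $y_r^+$ lies in $\Psi$, and $m'$ involves no variable from $\Psi$.*
* (d) *$\mathcal C_{\Phi\setminus\Psi}$ is closed under tensor products.*

*Proof.* (a) Let $G$ be the set of monomials in the variables from $\Phi$. By (C1), if $m\in G$ is $j$-dominant, then all monomials of $E_j(m)$ lie in $G$.

Suppose $\chi_q(V_x)$ contains a monomial $m'\notin G$, and choose one whose weight has maximal height. Since $m'\ne Y_x$, it is not $j$-dominant for some $j$. Write $\chi_q(V_x)=\sum b_mE_j(m)$. Then $m'$ occurs in some $E_j(m)$ with $b_m\ne0$, and this $m$ is outside $G$ and strictly higher than $m'$. Now take a highest $m\notin G$ with $b_m\neq0$. It occurs in no other term of the sum, so it occurs in $\chi_q(V_x)$. This contradicts the choice of $m'$. The last assertion follows because $Y_{\mathcal Dx}^{-1}$ occurs in $\chi_q(V_x)$.

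(b) The index $\overline{\mathcal Dx}$ lies in the cut complementary to $\overline{\mathcal D\Phi}$. By (a) and (F2), $\chi_q(V_x)$ involves no variable from $\mathcal D\Phi$. By (a), $\chi_q(V_y)$ involves only such variables. The product of the two characters thus has exactly one dominant monomial, with multiplicity one. So both tensor products are isomorphic to $L(Y_xY_y)$.

(c) Suppose some $y_r^+$ lies in $\Psi$, and choose one of maximal degree. If $Y_{y_r^+}$ had positive exponent in some $A_{y_l}^{-1}$, then $y_l^+$ would have larger degree and would lie in $\Psi$ by (C2). Hence $Y_{y_r^+}$ has negative exponent in $m'$, a contradiction. By (C2), no $\operatorname{supp}A_{y_r}$ meets $\Psi$.

(d) By (F3) it suffices to consider composition factors of tensor products of modules $V_x$ with $x\in\Phi\setminus\Psi$. Apply (a) and (c) to their highest monomials. ∎

For a cut $\Phi$ define
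$$S=\Phi[-2dk]\setminus\Phi,\qquad T=\Phi[-2dk]\setminus\mathcal D\Phi.$$
By Lemma 1, $\mathcal C_S$ and $\mathcal C_T$ are closed under tensor products, and
$$S\cup\mathcal DS\subset T.\tag{3}$$
A row at node $i$ that meets $S$ does so in a segment of $t_ik$ elements. A module is *frozen* if it is a tensor product, possibly empty, of the KR modules of these full segments.

We prove Theorem A for $\mathcal C_S$ and Theorem B for $\mathcal C_T$, for every cut $\Phi$.

**Comparison with [LLP].** Let $(\Delta,\sigma,\xi)$ be a Q-datum in the sense of [FO]. Here $\Delta$ is a simply-laced diagram, $I$ is its set of $\sigma$-orbits, and the orbit $i$ of a vertex $\imath$ has $d_\imath=d_i$ elements. The height function $\xi$ satisfies two conditions:

* If $\imath\sim\jmath$ and $d_\imath=d_\jmath$, then $|\xi_\imath-\xi_\jmath|=d_\imath$.
* An orbit of size $d>1$ adjacent to a fixed vertex $\imath$ contains a vertex $\jmath$ with $|\xi_\imath-\xi_\jmath|=1$ and $\xi_{\sigma^l\jmath}=\xi_\jmath-2l$ for $0\le l<d$.

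These conditions imply
$$\xi_\jmath<\xi_\imath+2d_\imath\qquad(\imath\sim\jmath).\tag{4}$$
The set $\widehat\Delta=\{(\imath,s):s\equiv\xi_\imath \bmod 2d_\imath\}$ embeds in $I\times\mathbb Z$. For $x=(\imath,s)\in\widehat\Delta$, the support of $A_x$ consists of $x$, $x^+$ and the $(\jmath,s')\in\widehat\Delta$ with $\jmath\sim\imath$ and $s<s'<s+2d_\imath$. For $x\notin\widehat\Delta$ it is disjoint from $\widehat\Delta$. Therefore (4) shows that $\Phi=\{(\imath,s)\in\widehat\Delta:s>\xi_\imath\}$ is a cut. For this cut,
$$S=\{(\imath,s)\in\widehat\Delta:\ \xi_\imath-2dk+2\le s\le\xi_\imath\}$$
is the set $\sigma_{k-1}$ of [LLP]. Their category $\mathcal C_{k-1}$ is generated by the $V_x$, $x\in S$, under tensor products, subquotients and extensions. By Lemma 1(d) and (F3), it equals $\mathcal C_S$. The two notions of frozen module agree.

## 4. The BGG complex

Put $\hat I=I\cup\{0\}$, $\alpha_0=-\theta$ and $d_0=d$. The dot action on $P$ is given by
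$$s_i\cdot\nu=\nu-n_i(\nu)\alpha_i,\qquad d_i\,n_i(\nu)=(\nu+\rho,\alpha_i)+\delta_{i0}N/2.$$
Consequently
$$(\nu+s_i\cdot\nu+2\rho,\ \alpha_i)=-\delta_{i0}N.\tag{5}$$

Fix $\mu\in P_k$. Let $U^-$ be the algebra generated by the $f_i$, $i\in\hat I$. It is a domain. For a reduced expression $w=s_{i_l}\cdots s_{i_1}$ put
$$F_w=f_{i_l}^{(m_l)}\cdots f_{i_1}^{(m_1)},\qquad m_r=n_{i_r}(s_{i_{r-1}}\cdots s_{i_1}\cdot\mu)>0.$$
We recall the construction of the BGG resolution ([Lu, §39.3], [HK], [Ku, Chapter 9]). The element $F_w$ depends only on $w$. For $w\le w'$ in the Bruhat order, there is a unique $F_{w',w}\in U^-$ with $F_{w'}=F_{w',w}F_w$. There are signs $\epsilon(w,w')$ on the covering relations whose product around every square is $-1$. At $q=1$, these data define a resolution of $L_k(\mu)$ by Verma modules.

For a $U$-module $V$ define a complex by
$$C^j(V)=\bigoplus_{\ell(w)=j}V_{w\cdot\mu},\qquad \partial|_{V_{w\cdot\mu}}=\sum_{w'\text{ covers }w}\epsilon(w,w')F_{w',w}.$$
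It is finite-dimensional, it is an exact functor of $V$, and its Euler characteristic is $c_\mu(V)$. Write $H^j(V)$ for its cohomology. Call $V$ **acyclic** if $H^j(V)=0$ for all $j>0$.

The space $H^0(V)$ consists of the $v\in V_\mu$ with $f_i^{n_i(\mu)}v=0$ for all $i\in\hat I$. By $U_q(\mathfrak{sl}_2)$ theory, this condition means $e_iv=0$ for $i\in I$, and $e_0^{k+1}v=0$ for $i=0$. Thus **Theorem B follows once every $V\in\mathcal C_T$ is shown to be acyclic.**

### Rotation

We use the coproduct $\Delta(f_i)=f_i\otimes K_i^{-1}+1\otimes f_i$. Let $V(c)$ be the twist of $V$ by $e_0\mapsto ce_0$, $f_0\mapsto c^{-1}f_0$. Then $V_x(q^n)\cong V_{x[\pm n]}$. The sign depends on conventions and will not matter.

**Proposition 2.** *For all $U$-modules $V,V'$, the complexes $C^\bullet(V\otimes V')$ and $C^\bullet(V'(q^N)\otimes V)$ are isomorphic.*

*Proof.* Let $B=U^-\rtimes P$, with group elements $K_\eta$ satisfying $K_\eta f_i=q^{-(\eta,\alpha_i)}f_iK_\eta$. After fixing a suitable root of $q$, let $K_\eta$ act on vectors of weight $\nu$ by $q^{(\eta,\nu)}$. Identify $V'(q^N)\otimes V$ with $V\otimes V'$ by the flip. The two actions of $U^-$ are then given by the homomorphisms $\Delta,\Delta':U^-\to B\otimes B$ with
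$$\Delta(f_i)=f_i\otimes K_{-\alpha_i}+1\otimes f_i,\qquad \Delta'(f_i)=f_i\otimes1+q^{-\delta_{i0}N}K_{-\alpha_i}\otimes f_i.$$

For $\nu\in P$, let $J_\nu$ be the left ideal of $B\otimes B$ generated by the elements $K_\eta\otimes K_\eta-q^{(\eta,\nu)}$. It kills $(V\otimes V')_\nu$, and $B\otimes B=(U^-\otimes B)\oplus J_\nu$. Let $\Delta'_\nu(F)$ be the component of $\Delta'(F)$ in $U^-\otimes B$. If $G\in U^-$ has weight $\beta$, then $J_{\nu+\beta}\Delta'(G)\subset J_\nu$, so
$$\Delta'_\nu(FG)=\Delta'_{\nu+\beta}(F)\,\Delta'_\nu(G).\tag{6}$$

Put $\kappa_\nu=1\otimes K_{-\nu-2\rho}$. We claim that for $w\le w'$,
$$\kappa_{w'\cdot\mu}\,\Delta(F_{w',w})=\Delta'_{w\cdot\mu}(F_{w',w})\,\kappa_{w\cdot\mu}\quad\text{in }U^-\otimes B.\tag{7}$$

First let $w'=s_iw>w$. Put $\nu=w\cdot\mu$, $n=n_i(\nu)$ and $\nu'=\nu-n\alpha_i$, so that $F_{w',w}=f_i^{(n)}$. The $q$-binomial theorem gives
$$\kappa_{\nu'}\Delta(f_i^{(n)})=\sum_{a+b=n}q^{\,d_iab+b(\nu'+2\rho,\alpha_i)}\,f_i^{(a)}\otimes f_i^{(b)}K_{b\alpha_i-\nu-2\rho},$$
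$$\Delta'_\nu(f_i^{(n)})\kappa_\nu=\sum_{a+b=n}q^{\,d_iab-b\delta_{i0}N-b(\nu,\alpha_i)}\,f_i^{(a)}\otimes f_i^{(b)}K_{b\alpha_i-\nu-2\rho}.$$
These agree by (5). Composing along a reduced expression and using (6) proves (7) for $w=1$ and every $w'$.

For general $w\le w'$, multiply both sides of (7) on the right by $\Delta(F_w)\neq0$. By (6) and the case just proved, both products equal $\Delta'_\mu(F_{w'})\kappa_\mu$. The algebra $U^-\otimes U^-$ is the negative part of the quantum group of $\hat{\mathfrak g}\oplus\hat{\mathfrak g}$, so it is a domain. Its skew Laurent extension $U^-\otimes B$ is then a domain too. Cancelling $\Delta(F_w)$ proves (7).

By (7), the operators $\kappa_{w\cdot\mu}$ followed by the flip form an isomorphism of complexes. ∎

### Specialization

The $\mathbb A$-form $U^-_{\mathbb A}$ is free and reduces at $q=1$ to the domain $U(\hat{\mathfrak n}^-)$. Each $F_w$ lies in it and has nonzero reduction. It follows that $F_{w',w}\in U^-_{\mathbb A}$: otherwise, clearing the pole in $F_{w'}=F_{w',w}F_w$ and reducing would produce zero divisors.

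The reductions of the $F_{w',w}$ define complexes $C^\bullet(M)$ for finite-dimensional $\mathfrak g[z]$-modules $M$. Let $V$ be a dual of $L(m)$, and let $X$ and $a$ be as in (F5). The dual lattice in $V$ reduces to $X_{(a)}^*$, so semicontinuity gives
$$\dim H^j(V)\le\dim H^j(X_{(a)}^*).\tag{8}$$

**Lemma 3.** *For a finite-dimensional graded $\mathfrak g[z]$-module $X$ and any $a\in\mathbb C$,*
$$\dim H^j(X_{(a)}^*)\le\dim H_j(\mathfrak g[z],\mathfrak g;\,X\otimes L_k(\mu)).$$

*Proof.* For $c\ne0$, the grading identifies $X_{(ca)}$ with the pull-back of $X_{(a)}$ under $z\mapsto cz$. This pull-back only rescales $f_0$. The two complexes are therefore isomorphic, by rescaling the summand indexed by $w$ by $c^{\deg_{f_0}F_w}$. So the left side is constant for $a\ne0$. The differentials are polynomial in $a$, so by semicontinuity it suffices to treat $a=0$.

Put $\mathfrak i=\mathfrak h\oplus\hat{\mathfrak n}^-\subset\mathfrak g[z]$. Verma modules are projective among weight $\mathfrak i$-modules. The classical BGG resolution therefore gives
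$$H^j(X^*)=\operatorname{Ext}^j_{(\mathfrak i,\mathfrak h)}(L_k(\mu),X^*)=H_j(\mathfrak i,\mathfrak h;\,X\otimes L_k(\mu))^*.$$
If $E$ is a direct sum of finite-dimensional $\mathfrak g$-modules, Kostant's theorem says that the zero weight space of $H_\bullet(\mathfrak n^-,E)$ is $E/\mathfrak gE$, in degree zero. The Hochschild–Serre spectral sequence for the ideal $z\mathfrak g[z]$ thus lets us replace $(\mathfrak i,\mathfrak h)$ by $(\mathfrak g[z],\mathfrak g)$. ∎

**Proposition 4.** *If $V=V_{x_1}\otimes\dots\otimes V_{x_n}$ is simple, it is acyclic.*

*Proof.* The module $V$ is a dual of a simple tensor product $L(m)$ of fundamental modules. The dimension formula in (F5) forces $X=W(\operatorname{wt}m)$. Apply (8), Lemma 3 and (F6). ∎

## 5. Proofs of Theorem B and Theorem A(1)

Let $x,y\in T$ and $r\ge1$. Then $x\notin\mathcal D\Phi$, while
$$y[rN]\in\Phi[rN-2dk]\subset\Phi[2dh^\vee]=\mathcal D(\mathcal D\Phi).$$
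Apply Lemma 1(b) to the cut $\mathcal D\Phi$. Since the roles of $x$ and $y$ can be exchanged, we obtain
$$V_x(q^{aN})\otimes V_y(q^{bN})\cong V_y(q^{bN})\otimes V_x(q^{aN})\ \text{ is simple}\tag{9}$$
for all $x,y\in T$ and all integers $a\ne b$.

**Step 1: every $V_{x_1}\otimes\dots\otimes V_{x_n}$ with $x_r\in T$ is acyclic.** For $0\le j\le n$ put
$$M_j=\bigotimes_{r=1}^nV_{x_r}(q^{N\min(r,j)}).$$
For $j<n$, write $M_j=M'\otimes M''$, where $M'$ consists of the first $j$ factors. By (9), every factor of $M''(q^N)$ commutes with every factor of $M'$. Proposition 2 gives
$$C^\bullet(M_j)\cong C^\bullet(M''(q^N)\otimes M')\cong C^\bullet(M'\otimes M''(q^N))=C^\bullet(M_{j+1}).$$
By (9) and (F3), $M_n$ is simple. It is acyclic by Proposition 4, and hence so is $M_0$.

**Step 2: every $V\in\mathcal C_T$ is acyclic.** Acyclicity is preserved by extensions, so we may assume $V=L(m)$. We use induction on the height of $\operatorname{wt}m$. By (F3) there is an exact sequence
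$$0\to K\to M\to L(m)\to0$$
with $M$ as in Step 1. The composition factors of $K$ have smaller highest weights, and they lie in $\mathcal C_T$ by Lemma 1(d). So $K$ is acyclic. For $j>0$, the exact sequence
$$H^j(M)\to H^j(L(m))\to H^{j+1}(K)$$
gives $H^j(L(m))=0$. This proves Theorem B. In particular, $\phi\ge0$ on $\mathcal C_T$.

**Step 3: nonvanishing.** Let $V=L(m)\in\mathcal C_S$, and let $V^*=L(\mathcal Dm)$ be its dual. By (3), $V\otimes V^*\in\mathcal C_T$. The trivial module is one of its composition factors, so
$$\phi(V)\phi(V^*)-1\ge0.$$
Hence $\phi(V)\ne0$, and $\phi(V)$ is positive. Summing over composition factors proves Theorem A(1). ∎

## 6. Proof of Theorem C

Take $\Phi=\{s>0\}$. Then $S=\{-2dk<s\le0\}$ and $T=\{-2dk<s\le dh^\vee\}$. At each node $i$, the set $S$ contains a segment of length $n=t_ik$, and $T$ contains one of length $n+1$. Since $\phi$ ignores spectral parameters, Theorem A(1) shows that $Q^{(i)}_m$ is positive for $0\le m\le n$.

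**The first zero.** We show that $Q^{(i)}_{n+1}=0$. Choose $V=W^{(i)}_{n+1}$ in $\mathcal C_T$. It is acyclic, so it suffices to prove $H^0(V)=0$ for each $\mu$.

The module $V$ is a dual of a KR module at the node $j=i^*$. Let $X$ be attached to that KR module by (F5), with generator $v$ of weight $\lambda=(n+1)\omega_j$. The weight space $X_{\lambda-\alpha_j}$ is one-dimensional, so $(f_j\otimes z)v=bf_jv$ for a scalar $b$. Applying $e_j$ gives $b=0$. Thus $X$ is a quotient of the graded module
$$X'=W(\lambda)/\langle(f_j\otimes z)v\rangle.$$
Suppose $H^0(V)\ne0$. Then (8), left exactness of $H^0$ and Lemma 3 show that $X'\otimes L_k(\mu)$ has nonzero $\mathfrak g[z]$-coinvariants. Hence there is a nonzero $\mathfrak g[z]$-map from $X'$ to the graded dual of $L_k(\mu)$, which is integrable of level $-k$.

The image of $v$ is nonzero and is killed by $f_j\otimes z$. This is the lowering operator of the $\mathfrak{sl}_2$ attached to the real root $\alpha_j+\delta$, whose coroot is $h_j+t_jc$. The image of $v$ has weight $n+1-t_jk=1$ for this coroot. A lowest weight vector in an integrable module cannot have positive weight. Hence $Q^{(i)}_{n+1}=0$.

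**Part 1.** Equation (2) at $m=t_ik$ now gives $\sum_ja_{ij}\log D^{(j)}_{t_jk}=0$ for every $i$. The Cartan matrix is invertible, so $D^{(i)}_n=1$. A positive element of quantum dimension 1 is a simple current.

**Part 2.** Choose $W=W^{(i)}_n$ in $\mathcal C_S$. Split the ordered tensor product in (F3) after $n-m$ factors. It surjects onto $W'\otimes W''$, where $W',W''\in\mathcal C_S$ are KR modules of lengths $n-m$ and $m$. Thus $W'\otimes W''$ is generated by its highest weight vector and surjects onto $W$.

By adjunction, $W'$ embeds in $W\otimes(W'')^*$ for one of the two duals. By (3), this tensor product lies in $\mathcal C_T$ or in $\mathcal C_{\mathcal D^{-1}T}$. Theorem B applies to both categories, so
$$Q^{(i)}_n(Q^{(i)}_m)^*-Q^{(i)}_{n-m}\ge0.$$
Therefore $D^{(i)}_m\ge D^{(i)}_{n-m}$. Replacing $m$ by $n-m$ gives equality. The displayed nonnegative element thus has quantum dimension zero, so it vanishes.

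**Part 3.** By (2) and positivity, the ratios $\gamma^{(i)}_m=D^{(i)}_m/D^{(i)}_{m-1}$ strictly decrease for $1\le m\le n$. By Part 2,
$$\gamma^{(i)}_m\,\gamma^{(i)}_{n+1-m}=1.\tag{10}$$
Hence $\gamma^{(i)}_m>1$ for $m\le n/2$.

**Part 4.** We treat one node directly and propagate zeros by the $Q$-system, in the spirit of [Lee, Gl].

By [Ch1], there is a long simple root $\alpha_a$ for which one of the following holds over $U_q(\mathfrak g)$:

* $\langle\omega_a,\theta^\vee\rangle=1$ and $W^{(a)}_m\cong V(m\omega_a)$;
* in types $E_8,F_4,G_2$, $\omega_a=\theta$ and $W^{(a)}_m\cong\bigoplus_{l=0}^mV(l\omega_a)$.

Raising $\alpha_a$ by simple reflections gives a chain of long roots $\alpha_a=\beta_1,\dots,\beta_{h^\vee-1}=\theta$. Each step adds one simple coroot to $\beta_r^\vee$, so $\langle\rho,\beta_r^\vee\rangle=r$. In both cases $\langle\omega_a,\beta_r^\vee\rangle=1$ for $r\le h^\vee-2$.

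For $k+2\le l<k+h^\vee$, put $r=k+h^\vee-l$. Then $\langle l\omega_a+\rho,\beta_r^\vee\rangle=k+h^\vee$, so $V(l\omega_a)$ maps to zero in $R_k$. Together with $Q^{(a)}_{k+1}=0$, this proves Part 4 at the node $a$.

Now suppose Part 4 holds at $j$, and let $i$ be adjacent to $j$. We know that $Q^{(i)}_{t_ik+1}=0$. Let $t_ik+1<m<t_i(k+h^\vee)$, and assume $Q^{(i)}_{m-1}=0$. Among the factors of the product in (2) are $Q^{(j)}_{\lfloor t_jm/t_i\rfloor}$ and $Q^{(j)}_{\lceil t_jm/t_i\rceil}$, which may be the same factor. Since $h^\vee\ge2$, one of these indices lies strictly between $t_jk$ and $t_j(k+h^\vee)$. Hence $(Q^{(i)}_m)^2=0$. The Verlinde ring is reduced, so $Q^{(i)}_m=0$. Induction on $m$ and connectedness of the Dynkin diagram finish the proof. ∎

In particular, Theorem A(1) is sharp in every type: it fails if any one segment of $S$ is lengthened by one element.

## 7. Proof of Theorem A(2)

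Let $\Phi$ again be any cut. By Theorem A(1), $\phi(V)$ is a simple current exactly when $\operatorname{qdim}V=1$, and then $V$ is simple. Frozen modules have quantum dimension 1 by Theorem C. It remains to show that $\operatorname{qdim}L(m)=1$ forces $L(m)$ to be frozen.

Write $D(m)=\operatorname{qdim}L(m)$. Define a multiplicative function $\gamma$ on monomials in the variables from $S$ as follows. If $x$ lies at node $i$ and is the $r$-th element of its segment, counted from the largest degree, put $\gamma(Y_x)=\gamma^{(i)}_r$. Call a dominant monomial $m$ *increasing* if $u_x(m)\le u_{x^+}(m)$ whenever $x,x^+\in S$.

**Lemma 5.** *For $L(m)\in\mathcal C_S$ we have $D(m)\ge\gamma(m)$, with equality if and only if $m$ is increasing.*

*Proof.* An increasing $m$ is a product of monomials $Y_xY_{x^+}\cdots Y_y$ with $y\in S$ and $y^+\in\Phi$. By (F4) and Lemma 1(c), the tensor product of the corresponding KR modules has only one dominant monomial. It is therefore $L(m)$, and $D(m)=\gamma(m)$ by telescoping.

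For general $m$, choose an increasing $g$ such that $mg$ is increasing. The module $L(mg)$ is a composition factor of $L(m)\otimes L(g)$. Theorem A(1) gives
$$D(m)\gamma(g)\ge D(mg)=\gamma(m)\gamma(g),$$
with equality only if $L(m)\otimes L(g)\cong L(mg)$.

For any dominant $m'$, the coefficient of $A_x^{-1}$ in $\chi_q(L(m'))/m'$ is $\max(u_x(m')-u_{x^+}(m'),0)$. Indeed, by restriction to $U_{q^{d_i}}(\widehat{\mathfrak{sl}}_2)$ and [CP1], it counts the strings ending at $x$ in the decomposition of $m'$ into strings in general position. These coefficients add under tensor products. For $x,x^+\in S$ the coefficient is zero for $mg$. So in the case of equality it is zero for $m$, and $m$ is increasing. ∎

The set $\bar S$ is the set "$S$" attached to the cut complementary to $\overline{\Phi[-2dk]}$. By (F2), $L(\bar m)$ and $L(m)$ have the same ordinary character, so $D(\bar m)=D(m)$. Reflection reverses each segment, so by (10) the function $\gamma$ of $\bar S$ takes the value $\gamma(m)^{-1}$ at $\bar m$. Lemma 5 for $S$ and $\bar S$ gives
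$$D(m)\ge\max\big(\gamma(m),\gamma(m)^{-1}\big).$$
If $D(m)=1$, both inequalities are equalities. Then $m$ and $\bar m$ are both increasing, so $u_x(m)$ is constant on each segment of $S$. By the first paragraph of the proof of Lemma 5, $L(m)$ is frozen. ∎

## References

[Ch1] V. Chari, On the fermionic formula and the Kirillov–Reshetikhin conjecture, IMRN 2001.

[Ch2] V. Chari, Braid group actions and tensor products, IMRN 2002.

[CP1] V. Chari, A. Pressley, Quantum affine algebras, Comm. Math. Phys. 142 (1991).

[CP2] V. Chari, A. Pressley, Weyl modules for classical and quantum affine algebras, Represent. Theory 5 (2001).

[DJO] E. Date, M. Jimbo, M. Okado, Crystal base and $q$-vertex operators, Comm. Math. Phys. 155 (1993).

[FL] G. Fourier, P. Littelmann, Weyl modules, Demazure modules, KR-modules, crystals, fusion products and limit constructions, Adv. Math. 211 (2007).

[FM] E. Frenkel, E. Mukhin, Combinatorics of $q$-characters of finite-dimensional representations of quantum affine algebras, Comm. Math. Phys. 216 (2001).

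[FO] R. Fujita, S.-j. Oh, Q-data and representation theory of untwisted quantum affine algebras, Comm. Math. Phys. 384 (2021).

[FR1] I. Frenkel, N. Reshetikhin, Quantum affine algebras and holonomic difference equations, Comm. Math. Phys. 146 (1992).

[FR2] E. Frenkel, N. Reshetikhin, The $q$-characters of representations of quantum affine algebras and deformations of $W$-algebras, Contemp. Math. 248 (1999).

[Gl] A.-S. Gleitz, On the KNS conjecture in type $E$, Ann. Comb. 18 (2014).

[H1] D. Hernandez, The Kirillov–Reshetikhin conjecture and solutions of $T$-systems, J. Reine Angew. Math. 596 (2006).

[H2] D. Hernandez, On minimal affinizations of representations of quantum groups, Comm. Math. Phys. 276 (2007).

[H3] D. Hernandez, Simple tensor products, Invent. Math. 181 (2010).

[HK] I. Heckenberger, S. Kolb, On the Bernstein–Gelfand–Gelfand resolution for Kac–Moody algebras and quantized enveloping algebras, Transform. Groups 12 (2007).

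[HL] D. Hernandez, B. Leclerc, Cluster algebras and quantum affine algebras, Duke Math. J. 154 (2010).

[Ka] M. Kashiwara, On level-zero representations of quantized affine algebras, Duke Math. J. 112 (2002).

[KL] S. Kato, S. Loktev, A Weyl module stratification of integrable representations, Comm. Math. Phys. 368 (2019), arXiv:1712.03508.

[KNS] A. Kuniba, T. Nakanishi, J. Suzuki, $T$-systems and $Y$-systems in integrable systems, J. Phys. A 44 (2011).

[Ku] S. Kumar, *Kac–Moody Groups, their Flag Varieties and Representation Theory*, Birkhäuser, 2002.

[Lee] C.-h. Lee, Positivity and periodicity of $Q$-systems in the WZW fusion ring, Adv. Math. 311 (2017).

[LLP] C.-h. Lee, J.-R. Li, E. Park, Verlinde rings and cluster algebras arising from quantum affine algebras, arXiv:2412.14601.

[Lu] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.

[Mi] Y. Mizuno, Rotation fixed points of undecorated braid varieties and fusion rings of affine Lie algebras, arXiv:2610.02034.

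[Na1] H. Nakajima, $t$-analogs of $q$-characters of Kirillov–Reshetikhin modules of quantum affine algebras, Represent. Theory 7 (2003).

[Na2] H. Nakajima, Euler numbers of Hilbert schemes of points on simple surface singularities and quantum dimensions of standard modules of quantum affine algebras, Kyoto J. Math. 61 (2021).

[Nao] K. Naoi, Weyl modules, Demazure modules and finite crystals for non-simply laced type, Adv. Math. 229 (2012).

[Te] C. Teleman, Lie algebra cohomology and the fusion rules, Comm. Math. Phys. 173 (1995).
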